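# A Replica Formula for Arbitrary Bulk Spectra and an Application to Optimal Recovery of Spiked Eigenvectors of High-dimensional Covariance Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the generalized spiked covariance model with an arbitrary bulk spectrum, unknown bulk eigenvectors, and a spiked eigenvector drawn from a product prior with finite variance. We prove an explicit one-dimensional variational formula for the limiting mutual information between this eigenvector and a Gaussian sample. For all but countably many aspect ratios, we also determine the best accuracy that any estimator can attain. No assumption of weak signal or of a nearly white bulk is made. The proof rests on a theorem for Gaussian vectors observed through a random rotation. The same theorem proves the replica predictions for the mutual information of spiked matrices with orthogonally invariant noise and of linear regression with a bounded orthogonally invariant design.

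*MSC:* Primary 60B20, 62H25; secondary 94A17.
*Keywords:* generalized spiked model, principal component analysis, mutual information, replica formula, orthogonally invariant ensembles.

## 1. Introduction

Spiked covariance matrices are studied because they describe principal component analysis (PCA) in high dimension. For a general population spectrum, the existing theory tells us in detail what PCA does. It does not tell us how much the sample reveals about a principal component, or whether another procedure could do better. This paper answers both questions for one spike over an arbitrary bulk.

### 1.1. Background of the spiked model

Johnstone (2001) introduced the model with a white bulk. Its phase transition was found by Baik, Ben Arous and Péché (2005), and the sample eigenvectors were described by Paul (2007). Bai and Yao (2012) allowed an arbitrary bulk and showed that a spike $\alpha$ creates an outlier when $\phi'(\alpha)>0$, with $\phi$ as in (2.1) below. Jiang and Bai (2018) removed the block structure from that work and proved a universal central limit theorem for such spikes. Dobriban (2017) constructed tests for spikes that fail this condition.

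For white noise, the limits of all estimators are known through the work of Deshpande and Montanari (2014), Barbier et al. (2016), Lelarge and Miolane (2019) and Miolane (2017). Those proofs use the independence of the noise entries. In the generalized model, integrating out the unknown bulk eigenvectors destroys this independence and turns the likelihood into a spherical integral of full rank.

### 1.2. Our contribution to the spiked model

We show that the mutual information per coordinate converges to

$$\inf_{r\ge0}\Big\{i(r)+\frac12\int\log\big(1+\mathsf e(r)(J(\lambda)-1-r)\big)\,dF(\lambda)\Big\}.$$

Here $i$ and $\mathsf e$ are the mutual information and the minimal mean square error of a scalar Gaussian channel, and they depend only on the prior. The measure $F$ is the limiting spectral distribution, and $J$ is an explicit function that does not depend on the prior. The minimizer gives the best possible accuracy.

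Three consequences follow. First, for an unstructured eigenvector, the condition $\phi'(\alpha)>0$ of Jiang and Bai is necessary and sufficient for nontrivial recovery, and PCA is optimal. Second, for every non-Gaussian prior, PCA is strictly suboptimal above that threshold. Third, priors of small entropy allow recovery of spikes that create no outlier.

### 1.3. Related works on orthogonally invariant models

The same obstacle has appeared in two other problems. For a rank-one signal added to orthogonally invariant noise, Barbier, Camilli, Mondelli and Sáenz (2023) and Barbier, Camilli, Xu and Mondelli (2025) predicted the mutual information by the non-rigorous replica method. These predictions are the closest antecedents of our formula. Dudeja, Liu and Ma (2024) proved optimality results within a class of iterative algorithms.

For regression with an orthogonally invariant design, the prediction is due to Takeda, Uda and Kabashima (2006) and Tulino et al. (2013). It was proved for i.i.d. Gaussian designs by Reeves and Pfister (2019) and Barbier et al. (2019), and for certain product designs by Barbier et al. (2018). Li et al. (2024) proved it under a high-temperature condition that restricts the spread of the spectrum. We know of no earlier proof of either prediction for general spectra.

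### 1.4. Our contribution to orthogonally invariant models

We prove both predictions in Section 5. All three problems are reduced to one family of Gaussian models, indexed by a precision matrix. Rotation invariance gives a system of first-order equations for the limiting information on this family. Concavity then identifies the solution from its values at scalar precision matrices.

Several ideas are borrowed. Identifying a limit through a first-order equation and convexity follows Mourrat (2021) and Chen, Mourrat and Xia (2022), and is related to the adaptive interpolation of Barbier and Macris (2019). Our equations are a rigorous form of the consistency relation of Opper and Winther (2001). We derive them by integration by parts on the orthogonal group, as in Collins, Guionnet and Maurel-Segala (2009).

Section 2 describes the model, and Section 3 gives the main results. Section 4 discusses three cases, Section 5 gives the two further applications, and Section 6 concludes. The remaining proofs are in the Supplement.

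## 2. Problem Description and Preliminaries

We observe the columns of $\Sigma^{1/2}\mathbf X$, or equivalently the sufficient statistic $S=n^{-1}\Sigma^{1/2}\mathbf X\mathbf X^T\Sigma^{1/2}$.

**Assumption [A].** The $p\times n$ matrix $\mathbf X$ has i.i.d. $N(0,1)$ entries and is independent of $\Sigma$. Moreover, $p/n\to c\in(0,\infty)$.

**Assumption [B].** The eigenvalues $\alpha,t_2,\dots,t_p$ of $\Sigma$ are deterministic and lie in $[\tau,1/\tau]$ for a fixed $\tau>0$. The value $\alpha$ is fixed, and the empirical distribution of the $t_j$ converges to $H$.

**Assumption [C].** The eigenvector belonging to $\alpha$ is $v=\xi/|\xi|$. The $\xi_j$ are i.i.d. with a nondegenerate law $P$ satisfying $\mathrm E\xi_1^2=1$. If $\xi=0$, let $v$ be uniform on the sphere. Given $v$, the other eigenvectors form a uniformly distributed orthonormal basis of $v^\perp$.

**Assumption [D].** There is $d>0$ with $|t_j-\alpha|\ge d$ for all $j$ and $p$.

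Further spikes may be present among the $t_j$. Assumption D is used only for the lower bound on the optimal accuracy.

### 2.1. Phase transition and the function $J$

Let $F$ be the limiting spectral distribution of $S$, and let $\underline m$ be the Stieltjes transform of $cF+(1-c)\delta_0$. Then $z=\phi(-1/\underline m(z))$, where

$$\phi(x)=x\Big(1+c\int\frac{t}{x-t}\,dH(t)\Big).\tag{2.1}$$

The function $\underline m$ extends continuously to $\mathbb R\setminus\{0\}$, and $F$ has a density proportional to $\operatorname{Im}\underline m$ on $(0,\infty)$ (Silverstein, 1995; Silverstein and Choi, 1995). Define

$$J(\lambda)=\frac{\lambda\,|1+\alpha\underline m(\lambda)|^2}{c\,\alpha}\quad(\lambda>0),\qquad J(0)=\Big(1-\frac1c\Big)\big(1+\alpha\underline m(0)\big)\quad(\text{if }c>1).\tag{2.2}$$

The reciprocal $1/J$ is the eigenvector overlap profile of Ledoit and Péché (2011).

**Proposition 2.1.** *The spectral measure of $S$ at $v$ converges weakly in probability to a probability measure $\nu$. The density $dF/d\nu$ exists, is bounded, and equals $J$ $F$-almost everywhere. Put $q_0=1-\int J^{-1}dF\ge0$. If $\alpha\notin\operatorname{supp}H$, then $q_0=\alpha\phi'(\alpha)/\phi(\alpha)$ when $\phi'(\alpha)>0$, and $q_0=0$ otherwise.*

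Under Assumption D and $\phi'(\alpha)>0$, the number $q_0$ is the limiting squared overlap of $v$ with the outlier sample eigenvector (Paul, 2007; Ding, 2021).

### 2.2. Gaussian channels and the variational formula

Throughout, $\zeta$ denotes an independent standard Gaussian vector, $I$ is mutual information, and $\mathrm{KL}$ is relative entropy. We use four standard facts for random vectors $x,x'\in\mathbb R^p$ with finite second moments. The first three also hold conditionally.

- **(G1)** For diagonal $\Delta\ge0$, the information $I(x;\Delta^{1/2}x+\zeta)$ is concave in $\Delta$. Its derivative in $\Delta_{jj}$ is half the expected posterior variance of $x_j$ (Guo, Shamai and Verdú, 2005; Payaró and Palomar, 2009).
- **(G2)** $I(x;\sqrt s\,x+\zeta)\le\frac12\log\det(\mathbf I+s\operatorname{Cov}x)$.
- **(G3)** $|I(x;x+\zeta)-I(x';x'+\zeta)|\le C(p+\mathrm E|x|^2+\mathrm E|x'|^2)^{1/2}(\mathrm E|x-x'|^2)^{1/2}$ (Polyanskiy and Wu, 2016).
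- **(G4)** Let $y=\sqrt r\,\xi_1+\zeta$, $i(r)=I(\xi_1;y)$ and $\mathsf e(r)=\mathrm E\operatorname{Var}(\xi_1|y)$. Then $\mathsf e$ is continuous, $i'=\mathsf e/2$ and $0<\mathsf e(r)\le1/(1+r)$. For $r>0$ we have $\mathsf e'=-\mathrm E\operatorname{Var}(\xi_1|y)^2\le-\mathsf e^2$ (Guo et al., 2011).

By (G4), $\exp(2i)$ is concave. This is a form of the inequality of Costa (1985).

For a bounded random variable $J>0$ with $\mathrm EJ^{-1}\le1$, define

$$u_r(J)=i(r)+\tfrac12\mathrm E\log\big(1+\mathsf e(r)(J-1-r)\big),\qquad \mathcal I(J)=\inf_{r\ge0}u_r(J).\tag{2.3}$$

The argument of the logarithm has the form $A+BJ$ with $A\ge0$ and $B>0$. Hence

$$|\mathcal I(J+\Delta)-\mathcal I(J'+\Delta)|\le\tfrac12\mathrm E|\log J-\log J'|\qquad(\Delta\ge0).\tag{2.4}$$

The function $\Delta\mapsto\mathcal I(J+\Delta)$ is concave. Set

$$q=1-2\,\frac{d}{d\Delta}\mathcal I(J+\Delta)\Big|_{\Delta=0+}.$$

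**Proposition 2.2.** *If $P=N(0,1)$, then $\mathcal I(J)=\frac12\mathrm E\log J$ and $q=1-\mathrm EJ^{-1}$. If $P$ is not Gaussian, then (2.3) has a largest minimizer $r_*$, every minimizer satisfies*

$$\mathrm E\,\frac1{1+\mathsf e(r)(J-1-r)}=1,\tag{2.5}$$

*and $q=1-\mathsf e(r_*)$.*

In the covariance model, $J$ stands for $J(\lambda)$ with $\lambda\sim F$. We write $q(c)$ to show the dependence on the aspect ratio.

## 3. Main Results

### 3.1. Information and optimal accuracy in the generalized spiked model

Let $Q_p=\sup_{\hat v}\mathrm E\langle\hat v,v\rangle^2$, where the supremum is over all unit vectors computed from the sample.

**Theorem 3.1.** *Suppose that Assumptions A–C hold.*

*(i) $p^{-1}I(v;S)\to\mathcal I(J)$.*

*(ii) $\limsup Q_p\le q(c)$. If Assumption D also holds, then $\liminf Q_p\ge q(c')$ for every $c'>c$. In that case $q$ is nonincreasing, and $Q_p\to q(c)$ for all but countably many $c$.*

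*Proof.* Write $S=U\operatorname{diag}(\lambda)U^T$ with decreasing eigenvalues. Choose $U$ uniformly among the orthogonal matrices that diagonalize $S$. For a unit vector $g$, put $\nu_g=\sum_kg_k^2\delta_{\lambda_k}$. We first establish three properties.

- **(R1)** $\lambda$ is independent of $v$. Given $(\lambda,v)$, the matrix $U$ has a density $\exp\ell_\lambda(U^Tv)$ with respect to Haar measure.
- **(R2)** The empirical distribution $\hat F$ of $\lambda$ and the measure $\nu_{U^Tv}$ converge weakly in probability to $F$ and $\nu$. The support of $F$ is infinite, and $J=dF/d\nu$ exists and is bounded.
- **(R3)** $p^{-1}\sup_g|\ell_\lambda(g)|$ is uniformly integrable. There are $L$ and an increasing function $\varpi$ with $\varpi(0+)=0$ such that, with probability tending to one, $\max_k|\lambda_k|\le L$ and
$$|\ell_\lambda(g)-\ell_\lambda(g')|\le p\,\varpi\big(W_1(\nu_g,\nu_{g'})\big)\quad\text{for all }g,g'.$$

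Here $W_1$ is the Wasserstein distance. Property (R2) follows from Proposition 2.1.

For (R1), let $\mu_1\ge\dots\ge\mu_{p-1}$ be the eigenvalues of the compression of $S$ to $v^\perp$. They depend only on $\lambda$ and $g=U^Tv$. Put $T=\operatorname{diag}(t_j)$ and

$$h(\mu)=\log\int_{O(p-1)}\exp\Big(-\frac n2\operatorname{tr}T^{-1}O\operatorname{diag}(\mu)O^T\Big)dO .$$

When $\Sigma=\mathbf I$, the matrix $U$ is Haar distributed and independent of $\lambda$. The likelihood ratio with respect to that case gives (R1), with

$$\ell_\lambda(g)=-\frac n{2\alpha}\int s\,d\nu_g(s)+h(\mu)+\text{a function of }\lambda.$$

We turn to (R3). The function $h$ is symmetric and convex, and $|\partial_kh|\le n/(2\tau)$. On ordered vectors, $\partial_kh$ is therefore monotone in $k$. Summation by parts along the segment from $\mu$ to $\mu'$ gives

$$|h(\mu)-h(\mu')|\le Cn\max_j\Big|\sum_{k\le j}(\mu_k-\mu'_k)\Big|.\tag{3.1}$$

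By interlacing, $\chi_g(s)=\#\{\lambda_k>s\}-\#\{\mu_k>s\}$ takes values in $\{0,1\}$. Also $\sum_{k\le j}\mu_k=\min_{t\ge0}\{jt+\sum_k(\mu_k-t)_+\}$. Hence the maximum in (3.1) is at most

$$\sup_{t\ge0}\Big|\int_t^\infty(\chi_g-\chi_{g'})(s)\,ds\Big|\le\lambda_1.\tag{3.2}$$

Since $\exp\ell_\lambda$ is a probability density, $\sup|\ell_\lambda|\le Cp\lambda_1$. This gives uniform integrability.

Choose $L$ such that $\lambda_1\le L$ with probability tending to one. On this event, Cramer's rule gives, for $z>L$,

$$z\int\frac{d\nu_g(s)}{z-s}=\frac{z\prod_k(z-\mu_k)}{\prod_k(z-\lambda_k)}=\exp\int_0^L\frac{\chi_g(s)}{z-s}\,ds.$$

This is the Markov–Krein correspondence (Kerov, 1998). It shows that each moment of $\chi_g$ is a fixed polynomial in the moments of $\nu_g$. The indicators of $[t,L]$ can be approximated in $L^1[0,L]$, uniformly in $t$, by polynomials from a finite set. So the left side of (3.2) tends to zero with $W_1(\nu_g,\nu_{g'})$, uniformly in $p$. This proves (R3).

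To continue, we need the information in a Gaussian version of (R1).

### 3.2. The replica formula for a rotated Gaussian vector

Let $\sigma$ be the uniform law on the unit sphere, and let $\pi=\rho\,\sigma$ be another law on it. Draw $g\sim\pi$ independently of $v$. Then draw $U$ uniformly from $\{U\in O(p):U^Tv=g\}$. Given $v$, the Haar density of $U$ is $\rho(U^Tv)$. Its unconditional density is

$$Z(U)=\int\rho(U^Tv')\,P_p(dv'),$$

where $P_p$ is the law of $v$. With $D(\pi)=\mathrm E\log Z(U)$, we have

$$I(v;U)=\mathrm{KL}(\pi\|\sigma)-D(\pi).\tag{3.3}$$

The *Gaussian model* $(m,J)$ is the case $g=z/|z|$ with $z\sim N(m,J^{-1})$. We write $\pi_{m,J}$, $\rho_{m,J}$, $Z_{m,J}$ and $D(m,J)$ for the corresponding objects.

Fix positive weights $w_1,\dots,w_K$ with sum one. Divide the coordinates into $K$ blocks whose sizes satisfy $p_a/p\to w_a$. We identify $J\in(0,\infty)^K$ with the diagonal matrix equal to $J_a$ on block $a$. We also identify it with the random variable equal to $J_a$ with probability $w_a$. Put

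$$\mathcal D=\Big\{J:\sum_a\frac{w_a}{J_a}\le1\Big\},\qquad m_J=\Big(p-p\sum_a\frac{w_a}{J_a}\Big)^{1/2}(1,0,\dots,0)^T,$$

$$f_p(J)=\frac1{2p}\log\det J-\frac1pD(m_J,J).$$

**Theorem 3.2.** *For every $J\in\mathcal D$, $f_p(J)\to\mathcal I(J)$. Moreover, in the Gaussian model $(m_J,J)$ and for every $\Delta\in[0,\infty)^K$,*

$$p^{-1}I(z;\Delta^{1/2}z+\zeta\mid U)\to\mathcal I(J+\Delta)-\mathcal I(J).$$

The proof is in Supplement B. The next proposition, proved in Supplement C, transfers the theorem to spectral observations.

**Proposition 3.1.** *Let $v$ be as in Assumption C, and let $(\lambda,U)$ satisfy (R1)–(R3). Put $y_\Delta=\sqrt{\Delta p}\,v+\zeta$. Then for every $\Delta\ge0$,*

$$p^{-1}I(v;\lambda,U,y_\Delta)\to\mathcal I(J+\Delta),$$

*where $J$ has its law under $F$.*

### 3.3. Completing the proof of Theorem 3.1

Part (i) is Proposition 3.1 with $\Delta=0$.

*Upper bound in (ii).* Let $\Delta>0$ be a point of differentiability of $\mathcal I(J+\Delta)$, and put $q_\Delta=1-2\partial_\Delta\mathcal I(J+\Delta)$. By concavity, $q_\Delta\downarrow q$ as $\Delta\downarrow0$ along such points.

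Given $(S,y_\Delta)$, let $\bar v$ be the posterior mean of $v$ and let $\Gamma$ be the posterior covariance of $\sqrt p\,v$. Lemma A.4 gives $\mathrm E|\bar v|^2\to q_\Delta$ and $\mathrm E\|\Gamma\|=o(p)$. The posterior mean of $vv^T$ is $\bar v\bar v^T+\Gamma/p$. Hence every estimator satisfies

$$\mathrm E\langle\hat v,v\rangle^2\le q_\Delta+o(1),$$

even if it uses $y_\Delta$. The estimator $\bar v/|\bar v|$ attains this bound. Letting $\Delta\downarrow0$ gives $\limsup Q_p\le q(c)$.

*Lower bound in (ii).* We simulate the side information and then choose among the resulting estimates with held-out data. Fix $c'>c$ and $\varepsilon>0$. Let $S'$ be the covariance matrix of the first $\lfloor p/c'\rfloor$ observations. For arbitrarily small $\Delta>0$, the preceding paragraph gives an estimator $\hat v(S',y_\Delta)$ with mean squared overlap at least $q(c')-o(1)$.

Draw $N=\lceil\exp(2\Delta p)\rceil$ independent standard Gaussian vectors $\zeta_j$, and put $\hat v_j=\hat v(S',\zeta_j)$. Given $v$, the density of $y_\Delta$ relative to the law of $\zeta$ has second moment $\exp(\Delta p)$. Let $L_j$ be its value at $\zeta_j$. By Chebyshev's inequality, $N^{-1}\sum_jL_j\to1$ and

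$$N^{-1}\sum_jL_j\langle\hat v_j,v\rangle^2-\mathrm E\big[\langle\hat v(S',y_\Delta),v\rangle^2\mid S',v\big]\to0$$

in probability. A maximum dominates a weighted average, so

$$\mathrm E\max_j\langle\hat v_j,v\rangle^2\ge q(c')-o(1).\tag{3.4}$$

By Assumption D, there is a fixed polynomial $\sum_{l\le k}a_lx^l$ with $\|\sum_la_l\Sigma^l-vv^T\|\le\varepsilon$. Split the unused observations into $k$ groups of size proportional to $p$, with covariance matrices $S_1,\dots,S_k$. Put $B=\sum_la_lS_1\cdots S_l$. This device is in the spirit of Kong and Valiant (2017). For a unit vector $x$,

$$x^T(S_1\cdots S_l-\Sigma^l)x=\sum_{j\le l}x^TS_1\cdots S_{j-1}(S_j-\Sigma)\Sigma^{l-j}x.$$

Apply Bernstein's inequality to the $j$th term, conditionally on $\Sigma,S_1,\dots,S_{j-1}$. The event $\mathcal E=\{\max_j\|S_j\|\le C\}$ has probability tending to one for a suitable $C$. We obtain

$$\mathrm P\big(\mathcal E,\ |x^TBx-\langle x,v\rangle^2|>2\varepsilon\mid\Sigma\big)\le C\exp(-c_1p),$$

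where $c_1>0$ depends on neither $x$ nor $\Delta$.

Choose $2\Delta<c_1$. Given $\Sigma$, the $\hat v_j$ are independent of the held-out data, so a union bound applies to all of them. By (3.4), the $\hat v_j$ that maximizes $\hat v_j^TB\hat v_j$ has mean squared overlap at least $q(c')-4\varepsilon-o(1)$.

Thus $q(c')\le\liminf Q_p\le\limsup Q_p\le q(c)$ whenever $c'>c$. A monotone function has at most countably many discontinuities, which completes the proof. ∎

## 4. Case Study

Assumptions A–D are in force in this section.

**Case I: a white bulk.** Let $H=\delta_1$ and $\theta=\alpha-1$. Then $J(\lambda)=\theta(\phi(\alpha)-\lambda)/(c\alpha)$. Equation (2.5) says that $1+r=R_J(-\mathsf e(r))$, where $R_J$ is the $R$-transform of the law of $J$. The $R$-transform of the Marchenko–Pastur law is $1/(1-cx)$, so

$$r_*=\frac{\theta^2q}{c(1+\theta q)},\qquad q=1-\mathsf e(r_*).$$

These are the known equations for Johnstone's model (Miolane, 2017).

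**Case II: an unstructured eigenvector.** If $P=N(0,1)$, then $q=q_0$, which is continuous in $c$. For every bulk and every $c$,

$$Q_p\to\begin{cases}\alpha\phi'(\alpha)/\phi(\alpha),&\phi'(\alpha)>0,\\0,&\phi'(\alpha)\le0.\end{cases}$$

So PCA is optimal, whether the spike lies above the bulk, below it, or in a gap.

**Case III: a structured eigenvector.** Let $P$ be non-Gaussian, and put $\gamma=1/\mathsf e(r_*)-1-r_*\ge0$. By (2.5),

$$1-q=\int\frac{dF}{\gamma+J}.$$

The function $1/\mathsf e(r)-1-r$ is strictly increasing (Supplement D). Thus $\gamma=0$ forces $r_*=0$ and $q=q_0=0$. Whenever $\phi'(\alpha)>0$, we therefore have $q>q_0$.

Now let $P$ be centered and discrete, with Shannon entropy less than $\frac12\int\log J\,dF$. For large $r$ we have $u_r\le i(r)$, and $i(r)$ is at most this entropy. Since $u_0=\frac12\int\log J\,dF$, it follows that $r_*>0$ and $q>0$.

The integral equals $\mathrm{KL}(F\|\nu)$. It is positive, because $F$ and $\nu$ have the same first two moments only when $H=\delta_\alpha$. Thus sufficiently sparse three-point priors give $q>0$ for any given spike, including one that creates no outlier.

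## 5. Applications

### 5.1. Spiked matrices with orthogonally invariant noise

Let $V$ be a polynomial of positive even degree with positive leading coefficient. Let $W$ be a real symmetric $p\times p$ matrix with density proportional to $\exp(-\frac p2\operatorname{tr}V(W))$, independent of $v$. We observe $Y=\theta vv^T+W$.

We use the following standard facts (Anderson, Guionnet and Zeitouni, 2010; Pastur and Shcherbina, 2011). The spectral distribution of $W$ converges to a compactly supported measure $F$ with a density. The norm $\|W\|$ has bounded moments and stays below a constant with probability tending to one. The function $G(z)=\int(z-t)^{-1}dF(t)$ satisfies

$$G^2-V'G+Q=0,\qquad Q(z)=\int\frac{V'(z)-V'(t)}{z-t}\,dF(t).$$

**Theorem 5.1.** *Let $v$ be as in Assumption C, and let $J=1-\theta V'(\lambda)+\theta^2Q(\lambda)$ with $\lambda\sim F$. Then $p^{-1}I(v;Y)\to\mathcal I(J)$. No estimator has limiting mean squared overlap above $q$. The optimal value given $(Y,y_\Delta)$ tends to $q$ as $p\to\infty$ and then $\Delta\downarrow0$.*

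*Proof.* Property (R1) holds with

$$\ell_\lambda(g)=-\tfrac p2\operatorname{tr}V(\operatorname{diag}(\lambda)-\theta gg^T)+\text{a function of }\lambda.$$

The difference $\operatorname{tr}V(\operatorname{diag}(\lambda)-\theta gg^T)-\sum_kV(\lambda_k)$ is a fixed polynomial in the moments of $\nu_g$. This gives (R3).

By invariance, $v^T(z-W)^{-1}v\to G(z)$. Hence $v^T(z-Y)^{-1}v\to G/(1-\theta G)$, and $dF/d\nu=|1-\theta G(\lambda+\mathrm i0)|^2$. Where $F$ has positive density, $2\operatorname{Re}G=V'$ and $|G|^2=Q$. So $dF/d\nu=J$, which gives (R2).

Now apply Proposition 3.1 and the upper-bound argument of Section 3.3. The optimal overlap is monotone in $\Delta$, so the limit need not be restricted to points of differentiability. ∎

The function $1-J$ is the pre-processing function of Barbier, Camilli, Xu and Mondelli (2025), and (2.5) is their fixed-point equation.

### 5.2. Linear regression with an orthogonally invariant design

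**Theorem 5.2.** *Let $\xi$ be as in Assumption C. Let $A$ be an independent random matrix with $p$ columns, such that $AO$ has the law of $A$ for every $O\in O(p)$. Suppose that $\|A\|$ is bounded by a constant and that the spectral distribution of $A^TA$ converges in probability to $\mu$. Then*

$$\frac1pI(\xi;A\xi+\zeta\mid A)\to\inf_{r\ge0}\Big\{i(r)+\frac12\int\log\big(1+\mathsf e(r)(s-r)\big)\,d\mu(s)\Big\}.$$

*Proof.* Condition on the eigenvalues $s_k$ of $A^TA$. The observation is equivalent to $\operatorname{diag}(s)^{1/2}U^T\xi+\zeta$, with $U$ Haar distributed. By (G3), we may replace $\xi$ by $|z|v$, where $|z|$ is an independent $\chi_p$ variable. This gives the Gaussian model $(0,\mathbf I)$.

By (G3) and (2.4), we may also replace the $s_k$ by finitely many values of positive limiting frequency, with an arbitrarily small error. Theorem 3.2 with $J=\mathbf 1$ and $\Delta=s$ now gives the result. ∎

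Here (2.5) reads $r=R_\mu(-\mathsf e(r))$. At such a point, the expression in braces equals

$$i(r)-\tfrac12r\,\mathsf e(r)+\tfrac12\int_0^{\mathsf e(r)}R_\mu(-x)\,dx.$$

This is the replica potential in its usual form.

## 6. Conclusion

In the generalized spiked model, the information about a principal component depends on the spike, the bulk and the aspect ratio only through the law of $J$. The same formula governs invariant additive noise and invariant regression designs.

Our covariance results concern Gaussian samples and one structured eigenvector. We do not treat the joint recovery of several structured eigenvectors. We also make no claim that the optimal accuracy can be reached in polynomial time.

# Supplement

## A. Lemmas

Call $(m,J)$ *bounded* if $|m|\le M\sqrt p$ and $M^{-1}\mathbf I\le J\le M\mathbf I$ for a fixed $M$. Constants may depend on $M$ and $K$. Write $\varphi_{m,J}$ for the density of $N(m,J^{-1})$, and put

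$$\Psi(v,g)=\mathrm E[\log Z_{m,J}(U)\mid v,g],\qquad\Psi(g)=\int\Psi(v,g)\,P_p(dv).$$

**Lemma A.1.** *Let $(m,J)$ be bounded. The following hold for an arbitrary prior $P_p$.*

*(a) $|\log Z_{m,J}|\le C(p+|m|^2)$. This does not require the bound on $m$.*

*(b) $\log Z_{m,J}$ is $Cp$-Lipschitz in the operator norm, and $\Psi$ is $Cp$-Lipschitz in each argument. Also, $\Psi(g)$ is invariant under orthogonal maps that fix $m$ and commute with $J$.*

*(c) For every law $\pi$ on the sphere, $0\le D(\pi)-\int\Psi\,d\pi\le\mathrm{KL}(\pi\|\pi_{m,J})$.*

*Proof.* If $s_p$ is the area of the unit sphere, then

$$\rho_{m,J}(g)=s_p\int_0^\infty\varphi_{m,J}(Rg)R^{p-1}dR.\tag{A.1}$$

Up to factors $\exp(\pm C(p+|m|^2))$, the function $\varphi_{m,J}$ lies between two centered isotropic Gaussian densities. This proves (a).

Normalize the integrand in (A.1) to a probability law for $R$. Integration by parts gives $(g^TJg)\,\mathrm ER^2=p+(g^TJm)\,\mathrm ER$, so $\mathrm ER^2\le Cp$. Therefore

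$$|\nabla\log\rho_{m,J}|\le\mathrm E\big[R\,|J(Rg-m)|\big]\le Cp.$$

This gives the Lipschitz bound for $\log Z_{m,J}$. Any two unit vectors $g,g'$ are related by a rotation $O$ with $\|O-\mathbf I\|=|g-g'|$. Multiplying $U$ by such rotations on either side gives the bounds for $\Psi$. Right multiplication also gives the invariance.

The difference in (c) is the relative entropy between the two laws of $U$. So (c) is the data-processing inequality. ∎

**Lemma A.2.** *For bounded pairs, put $\eta=|m-m'|^2+\|J-J'\|_{\rm HS}^2$. Then*

$$|D(m,J)-D(m',J')|\le C(\eta+\sqrt{p\eta}).$$

*If $J$ is constant on blocks and $|m|-|m'|=o(\sqrt p)$, then $D(m,J)-D(m',J)=o(p)$, whatever the directions of $m$ and $m'$.*

*Proof.* The relative entropy between the two Gaussian laws is at most $C\eta$, and they can be coupled with $\mathrm E|z-z'|^2\le C\eta$. Their directions differ by at most $2|z-z'|/|z'|$, and $\mathrm E|z'|^{-2}\le C/p$. Lemma A.1 gives the first claim.

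For the second, let $E$ be spanned by the block components of $m$ and $m'$. It has dimension at most $2K$ and is invariant under $J$. Let $\tilde J$ be the identity on $E$ and equal to $J$ on $E^\perp$. By the first claim, replacing $J$ by $\tilde J$ changes $D$ by $O(\sqrt p)$.

The functional $D$ is unchanged when $\pi$ is rotated. Hence $D(m,\tilde J)$ depends on $m\in E$ only through $|m|$. Another use of the first claim finishes the proof. ∎

**Lemma A.3.** *Under Assumption C, in the Gaussian model $(m,J)$,*

$$\mathrm E|\log Z_{m,J}(U)-D(m,J)|=o(p),$$

*uniformly over bounded pairs with $J$ constant on blocks.*

*Proof.* Given $(v,g)$, the matrix $U$ is uniform on a coset of $O(p-1)$. Choose a unit vector in one block that is orthogonal to $m$ and $g$. Right multiplication by the associated reflection exchanges the two components of the coset and preserves $Z_{m,J}$.

The Poincaré constant of $SO(p-1)$ in the Hilbert–Schmidt metric is $O(1/p)$ (Anderson, Guionnet and Zeitouni, 2010, Section 4.4). So the conditional variance of $\log Z_{m,J}$ is $O(p)$.

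For fixed $v$, the Gaussian Poincaré inequality and $\mathrm E|z|^{-2}\le C/p$ give $\operatorname{Var}\Psi(v,z/|z|)=O(p)$.

Finally, $P_p$ is exchangeable, so $\Psi(v,g)$ is invariant under permutations of the coordinates of $v$. The empirical law of the $\xi_j$ converges in the quadratic Wasserstein distance. Hence two independent copies of $v$, after sorting, are at a distance that tends to zero in probability. Lemma A.1(b) completes the proof. ∎

**Lemma A.4.** *Let $x$ be a random vector with $\mathrm E|x|^2=O(p)$, and let $\mathcal Y$ be an observation. Suppose that*

$$G_p(t)=p^{-1}I(x;\sqrt t\,x+\zeta\mid\mathcal Y)\to G(t)$$

*near $t_0>0$, and that $G$ is differentiable at $t_0$. Consider the posterior law of $x$ given $\mathcal Y$ and $\sqrt{t_0}\,x+\zeta$. Let $\Gamma$ be its covariance. Let $K_s$ be the information of a further channel $\sqrt s\,x+\zeta'$ under this random law. Then*

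$$\frac{\mathrm E\operatorname{tr}\Gamma}p\to2G'(t_0),\qquad\frac{\mathrm E\|\Gamma\|}p\to0,\qquad\lim_{s\downarrow0}\limsup_p\frac1p\,\mathrm E\Big|\operatorname{tr}\Gamma-\frac{2K_s}s\Big|=0.$$

*Proof.* The first limit follows from (G1) and the convergence of derivatives of concave functions. By (G2),

$$\operatorname{tr}\Gamma-2K_s/s\ge\|\Gamma\|-s^{-1}\log(1+s\|\Gamma\|)\ge0.$$

Since $\mathrm EK_s=p(G_p(t_0+s)-G_p(t_0))$, the expectation of the left side, divided by $p$, tends to

$$2G'(t_0)-2\big(G(t_0+s)-G(t_0)\big)/s.$$

This tends to zero with $s$. For fixed $s$, the logarithm has expectation $O(\log p)$. The other two limits follow. ∎

## B. Proof of Theorem 3.2

By Lemmas A.1 and A.2, the functions $f_p$ are locally bounded and equicontinuous on $\mathcal D$. Pass to a subsequence on which they converge locally uniformly to $f$. We show that $f=\mathcal I$.

**Step 1: adding a Gaussian channel.** Start from the model $(m_J,J)$, and observe $y=\Delta^{1/2}z+\zeta$. Given $y$, we are in a Gaussian model $(m',J+\Delta)$. Here $m'$ is Gaussian with mean $m_J$ and covariance $J^{-1}-(J+\Delta)^{-1}$. In particular, $(|m'|-|m_{J+\Delta}|)/\sqrt p\to0$ in probability.

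Writing $\mathsf p$ for densities, Bayes' rule gives

$$\log\frac{\mathsf p(y|z)}{\mathsf p(y|U)}=\log\frac{\mathsf p(y|z)}{\mathsf p(y)}-\log Z_{m',J+\Delta}(U)+\log Z_{m_J,J}(U).\tag{B.1}$$

The first term on the right has mean $\frac12\log\det(J+\Delta)-\frac12\log\det J$ and variance $O(p)$. By Lemmas A.1–A.3, the other two terms, divided by $p$, converge in $L^1$ to constants. Taking expectations, we get

$$p^{-1}I(z;y\mid U)\to f(J+\Delta)-f(J).\tag{B.2}$$

The second assertion of the theorem will therefore follow from the first. By (G1) and (B.2), $f$ is concave near each interior point of the convex set $\mathcal D$. Hence it is concave on the interior.

In the model $(0,\mathbf I)$ we have $Z=1$, so $f(\mathbf 1)=0$. In that model, $U$ is independent of $Uz=|z|v$, and $\mathrm E\big||z|v-\xi\big|^2=o(p)$. By (G3) and (B.2),

$$f((1+s)\mathbf 1)=i(s)\qquad(s\ge0).\tag{B.3}$$

**Step 2: concentration of the posterior covariance.** Let $J$ be an interior point at which $f$ is differentiable, and put $\beta_a=2\partial_af(J)/w_a$. Choose $J^0\in\mathcal D$ with $J^0_a<J_a$ for all $a$. Start from the model $(m_{J^0},J^0)$, and observe a channel $y$ with $\Delta=J-J^0$. Given $y$, we are in a model $(m,J)$ with $m$ random.

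Let $\bar z$ and $\Gamma$ be the mean and covariance of $z$ given $(U,y)$, and put $\tilde z=z-\bar z$. Subscripts $a,b$ denote blocks.

Apply Lemma A.4 to $x=z_a$, with $\mathcal Y$ consisting of $U$ and the other blocks of $y$. Here $K_s$ is the conditional expectation, given $(U,y)$, of the information density of a further channel on block $a$. That density has a decomposition of the form (B.1), conditionally on $y$. Each of its three terms, divided by $p$, converges in $L^1$ to a constant. Hence so does $K_s/p$, and Lemma A.4 yields

$$p^{-1}\operatorname{tr}\Gamma_a\to w_a\beta_a\ \text{ in }L^1,\qquad\mathrm E\|\Gamma_a\|=o(p).$$

Since $\mathrm E\Gamma\le\operatorname{Cov}(z|y)=J^{-1}$, we also have $0\le\beta_a\le1/J_a$.

Next, write

$$\langle\tilde z_a,z_a\rangle-\operatorname{tr}\Gamma_a=\big(|z_a|^2-\mathrm E[|z_a|^2\mid U,y]\big)-\langle\bar z_a,\tilde z_a\rangle.$$

The first term on the right has variance $O(p)$. The second has absolute mean at most $(\mathrm E|z|^2\,\mathrm E\|\Gamma_a\|)^{1/2}=o(p)$. In the same way, $\mathrm E|\langle m_a,\tilde z_a\rangle|=o(p)$. After division by $p$, all these quantities have bounded moments of every order. Consequently,

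$$p^{-1}\langle\tilde z_a,z_a\rangle\to w_a\beta_a,\qquad p^{-1}\langle\tilde z_a,z_a-m_a\rangle\to w_a\beta_a\qquad\text{in }L^2.\tag{B.4}$$

**Step 3: integration by parts on $O(p)$.** Fix $y$, a coordinate $j$ in block $a$, and a coordinate $k$ in block $b\ne a$. By (A.1), with $z=RU^Tv'$ in the integrand,

$$Z_{m,J}(U)\,\Gamma_{jk}=s_p\iint(z_j-\bar z_j)(z_k-\bar z_k)\,\varphi_{m,J}(z)\,R^{p-1}dR\,P_p(dv').$$

The Haar integral of this function is unchanged when $U$ is multiplied on the right by a rotation of the $(j,k)$ plane. Differentiate in the angle. On functions of $z$, this applies the operator $z_k\partial_j-z_j\partial_k$. The terms containing derivatives of $\bar z$ vanish, because $\tilde z$ has conditional mean zero.

Given $y$, the density of $U$ is $Z_{m,J}$. Averaging over $y$ as well, we obtain

$$\mathrm E(\Gamma_{kk}-\Gamma_{jj})=\mathrm E\,\tilde z_j\tilde z_k\big[J_a(z_j-m_j)z_k-J_bz_j(z_k-m_k)\big].$$

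Summing over $j$ and $k$ gives

$$p_a\mathrm E\operatorname{tr}\Gamma_b-p_b\mathrm E\operatorname{tr}\Gamma_a=\mathrm E\big[J_a\langle\tilde z_a,z_a-m_a\rangle\langle\tilde z_b,z_b\rangle-J_b\langle\tilde z_a,z_a\rangle\langle\tilde z_b,z_b-m_b\rangle\big].$$

Divide by $p^2$ and use (B.4). The result is

$$\beta_b-\beta_a=(J_a-J_b)\beta_a\beta_b.$$

Thus either all $\beta_a$ vanish, or $1/\beta_a-J_a$ is a nonnegative number independent of $a$. In both cases there is $\kappa\in[0,1]$ with $\beta_a=\kappa/(1+\kappa(J_a-1))$ for all $a$. Equivalently,

$$\nabla f(J)=\nabla\Lambda_\kappa(J),\qquad\Lambda_\kappa(J)=\tfrac12\sum_aw_a\log\big(1+\kappa(J_a-1)\big).\tag{B.5}$$

At any interior point, the superdifferential of a concave function is the convex hull of its limiting gradients (Rockafellar, 1970, Theorem 25.6). So at every interior $J$, it is the convex hull of a nonempty set of vectors $\nabla\Lambda_\kappa(J)$.

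**Step 4: solving the equations.** Each $u_r$ equals $\Lambda_{\kappa(r)}$ plus a constant, where

$$\kappa(r)=\frac{\mathsf e(r)}{1-r\,\mathsf e(r)}\in[0,1].$$

The function $s\mapsto\exp\{2u_r((1+s)\mathbf 1)\}$ is the tangent line at $r$ to the concave function $\exp(2i)$. By (B.3), therefore, $f=\mathcal I=\min_ru_r$ at all constant vectors in $\mathcal D$.

For $\kappa\in[0,1]$, define

$$d_a=\frac1{1+\kappa(J_a-1)},\qquad\hat J=\frac{\sum_aw_ad_aJ_a}{\sum_aw_ad_a},\qquad X^\kappa_a=\frac{\hat J-J_a}{d_a}.$$

The definition of $\hat J$ implies that

$$\sum_aw_ad_a(\hat J-J_a)\psi(J_a)\le0\quad\text{for every nondecreasing }\psi.\tag{B.6}$$

Let $d_a'$ correspond to another value $\kappa'\in[0,1]$. Then $\kappa d_a-\kappa'd_a'=(\kappa-\kappa')d_ad_a'$, and $(\kappa-\kappa')d_a'/d_a$ is a nondecreasing function of $J_a$. By (B.6),

$$(\nabla\Lambda_\kappa-\nabla\Lambda_{\kappa'})\cdot X^\kappa=\tfrac12(\kappa-\kappa')\sum_aw_ad_a'(\hat J-J_a)\le0.\tag{B.7}$$

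Likewise, $1/(d_aJ_a)=\kappa+(1-\kappa)/J_a$ is positive and nonincreasing in $J_a$. Applying (B.6) to minus its square shows that the derivative of $\sum_aw_a/J_a$ in the direction $X^\kappa$ is nonpositive.

We claim the following minimum principle. *Let $h$ be locally Lipschitz on the interior of $\mathcal D$ and nonnegative at constant vectors. Suppose that at each interior $J$ there is $\kappa$ with*

$$\limsup_{t\downarrow0}\frac{h(J+tX^\kappa)-h(J)}t\le0.\tag{B.8}$$

*Then $h\ge0$.*

To prove it, fix an interior point $J^*$ and consider the compact set

$$\mathcal K=\Big\{J\in[\min_aJ_a^*,\max_aJ_a^*]^K:\sum_a\frac{w_a}{J_a}\le\sum_a\frac{w_a}{J_a^*}\Big\}.$$

For $\varepsilon>0$, minimize $h(J)+\varepsilon(\max_aJ_a-\min_aJ_a)$ over $\mathcal K$. Suppose that a minimizer $J$ is not constant. Then $X^\kappa$ is strictly negative on its largest coordinates and strictly positive on its smallest ones.

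For large $C$ and small $t$, the point $J+tX^\kappa+Ct^2\mathbf 1$ lies in $\mathcal K$. Along this curve, $\max_aJ_a-\min_aJ_a$ decreases at a positive linear rate, while $h$ increases by at most $o(t)$. This contradicts minimality. So the minimizer is constant and the minimum is nonnegative. Letting $\varepsilon\downarrow0$ gives $h(J^*)\ge0$.

We apply the principle twice.

*Upper bound.* Take $h=u_r-f$ and $\kappa=\kappa(r)$. The directional derivative of $f$ is the minimum over its supergradients. By Step 3 and (B.7), the derivative of $f$ in the direction $X^\kappa$ is at least $\nabla\Lambda_\kappa\cdot X^\kappa$. So (B.8) holds, and $f\le u_r$ for every $r$.

*Lower bound.* Take $h=f-\mathcal I=\sup_r(f-u_r)$. At a given $J$, choose $\kappa$ such that $\nabla\Lambda_\kappa(J)$ is a supergradient of $f$. Concavity and (B.7) give, for every $r$,

$$f(J+tX^\kappa)-f(J)\le t\,\nabla\Lambda_{\kappa(r)}\cdot X^\kappa\le u_r(J+tX^\kappa)-u_r(J)+Ct^2.$$

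The constant $C$ does not depend on $r$, because the second derivatives of $\Lambda_\kappa$ are locally bounded uniformly in $\kappa\in[0,1]$. So (B.8) holds, and $f\ge\mathcal I$.

Thus $f=\mathcal I$ on the interior of $\mathcal D$, and by continuity on all of $\mathcal D$. Every subsequential limit is the same, which proves the theorem. ∎

## C. Proof of Proposition 3.1

Let $g=U^Tv$. Given $(\lambda,v)$, it has the law $\pi_\lambda=\exp(\ell_\lambda)\sigma$.

**Step 1: an entropy bound.** We show that

$$\limsup_p\frac1p\,\mathrm E\,\mathrm{KL}(\pi_\lambda\|\sigma)\le\frac12\int\log J\,dF.\tag{C.1}$$

The expectation on the left is $\mathrm E\ell_\lambda(g)$. By uniform integrability, we may work on the event in (R3).

Fix $\varepsilon\in(0,1)$. Cover $[-L,L]$ by finitely many disjoint intervals $B$ of length at most $\varepsilon$, whose endpoints are not atoms of $\nu$. Put $\theta_B=(1-\varepsilon)\nu_g(B)+\varepsilon\hat F(B)$. Let $\mathcal A$ be the set of unit vectors $g'$ with $|\nu_{g'}(B)-\theta_B|\le p^{-3}$ for every $B$.

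Under $\sigma$, the masses $\nu_{g'}(B)$ of the intervals containing eigenvalues have a Dirichlet law with parameters $p\hat F(B)/2$. For these intervals, $\theta_B\ge\varepsilon/p$. Stirling's formula gives

$$-\log\sigma(\mathcal A)\le\frac p2\sum_B\hat F(B)\log\frac{\hat F(B)}{\theta_B}+O(\log p).$$

For $g'\in\mathcal A$ we have $W_1(\nu_g,\nu_{g'})\le C\varepsilon$. Since $\pi_\lambda(\mathcal A)\le1$, property (R3) implies

$$\ell_\lambda(g)\le-\log\sigma(\mathcal A)+p\,\varpi(C\varepsilon).$$

The sum above is bounded by $\log(1/\varepsilon)$. It converges in probability to the relative entropy of $F$ with respect to $(1-\varepsilon)\nu+\varepsilon F$ on the partition. By data processing and convexity, this limit is at most $\mathrm{KL}(F\|\nu)=\int\log J\,dF$. Letting $\varepsilon\downarrow0$ proves (C.1).

**Step 2: reduction to blocks.** For every $\varepsilon>0$, there is a finite partition of $\mathbb R$ into $\nu$-continuity sets $B_a$ with $w_a=F(B_a)>0$ such that

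$$\sum_a\int_{B_a}|\log J-\log J_a^\circ|\,dF\le\varepsilon,\qquad J_a^\circ=\frac{F(B_a)}{\nu(B_a)}.\tag{C.2}$$

To see this, take nested interval partitions that generate the Borel sets. By martingale convergence, the ratios $F(B)/\nu(B)$ tend to $J$ almost everywhere. Their logarithms are uniformly integrable under $F$, because the ratios are bounded and their reciprocals have $F$-integral at most one. This gives (C.2), except that some cells may be $F$-null.

Merge the null cells with a cell of smallest positive $F$-measure $w$. This changes the left side of (C.2) by at most $w\log(\|J\|_\infty/w)$. Since $F$ has infinite support, $w\to0$ as the partitions are refined.

Assign coordinate $k$ to block $a$ when $\lambda_k\in B_a$. The block proportions converge in probability to the $w_a$. Also $\sum_aw_a/J_a^\circ=1$, so $m_{J^\circ}=0$. The law $\pi^\circ=\pi_{0,J^\circ}$ has density $(\det J^\circ)^{1/2}(g^TJ^\circ g)^{-p/2}$.

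Under both $\pi_\lambda$ and $\pi^\circ$, we have $|g_a|^2\to w_a/J_a^\circ$ in probability. Hence $g^TJ^\circ g\to1$, and

$$\mathrm E\,\mathrm{KL}(\pi^\circ\|\sigma)=\frac p2\sum_aw_a\log J_a^\circ+o(p),$$

$$\mathrm E\,\mathrm{KL}(\pi_\lambda\|\pi^\circ)=\mathrm E\,\mathrm{KL}(\pi_\lambda\|\sigma)-\mathrm E\,\mathrm{KL}(\pi^\circ\|\sigma)+o(p).$$

By (C.1) and (C.2), both sides of the last identity lie between $-o(p)$ and $\varepsilon p+o(p)$.

**Step 3: comparison.** Condition on $y_\Delta$, and use the posterior of $v$ given $y_\Delta$ as the prior in (3.3) and Lemma A.1. The function $\Psi$ for the pair $(0,J^\circ)$ is $Cp$-Lipschitz and depends only on the norms $|g_a|$. These norms have the same limits under $\pi_\lambda$ and $\pi^\circ$. So Lemma A.1(c) gives

$$\mathrm E|D(\pi_\lambda)-D(\pi^\circ)|\le\mathrm E\,\mathrm{KL}(\pi_\lambda\|\pi^\circ)+o(p)\le\varepsilon p+o(p).$$

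By (3.3) and the chain rule, $I(v;\lambda,U,y_\Delta)$ differs by at most $2\varepsilon p+o(p)$ from the information $I(v;U,y_\Delta)$ in the Gaussian model $(0,J^\circ)$, averaged over the block sizes.

In that model, (3.3) and Theorem 3.2 give $I(v;U)=p\,\mathcal I(J^\circ)+o(p)$. Moreover, $\mathrm E|z-\sqrt p\,g|^2=o(p)$. By (G3) and Theorem 3.2,

$$I(v;y_\Delta\mid U)=I(z;\sqrt\Delta\,z+\zeta\mid U)+o(p)=p\,\mathcal I(J^\circ+\Delta)-p\,\mathcal I(J^\circ)+o(p).$$

Theorem 3.2 holds for every sequence of block sizes with the stated limits, and the normalized informations are bounded. It therefore applies to our random sizes. Adding the two terms gives $p\,\mathcal I(J^\circ+\Delta)+o(p)$. Finally, use (2.4) and (C.2), and let $\varepsilon\downarrow0$. ∎

## D. Proofs of Propositions 2.1 and 2.2

*Proof of Proposition 2.1.* Work in an eigenbasis of $\Sigma$. Let $x$ be the standardized data row belonging to $v$, and let $B$ be the $n\times n$ companion matrix formed from the other rows. The Schur complement formula and the independence of $x$ and $B$ give

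$$v^T(S-z)^{-1}v=\frac{-1}{z\big(1+\alpha n^{-1}x^T(B-z)^{-1}x\big)}\to\frac{-1}{z(1+\alpha\underline m(z))}$$

in probability. This identifies $\nu$. Stieltjes inversion gives (2.2), including the ratio of the atoms at zero when $c>1$.

Where $\lambda>0$ and $\operatorname{Im}\underline m(\lambda)>0$, take imaginary parts in $\lambda=\phi(-1/\underline m)$ and in the same equation multiplied by $\underline m$. This gives

$$c\int\frac{t^2|\underline m|^2}{|1+t\underline m|^2}\,dH=1,\qquad\lambda=c\int\frac t{|1+t\underline m|^2}\,dH.$$

Hence $\lambda|\underline m|^2\le1/\tau$, and $J$ is bounded.

The number $q_0$ is the mass of the part of $\nu$ that is singular with respect to $F$. It has no mass at zero: for $c>1$ that point is an atom of $F$, and for $c\le1$ we have $\underline m(z)\to\infty$ as $z\uparrow0$. Elsewhere, singular mass can occur only where $\underline m=-1/\alpha$.

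If $\alpha\notin\operatorname{supp}H$, this forces $\lambda=\phi(\alpha)$. Taking the residue shows that the mass there is $\alpha\phi'(\alpha)/\phi(\alpha)$. So there is no such mass when $\phi'(\alpha)\le0$. When $\phi'(\alpha)>0$, we do have $\underline m(\phi(\alpha))=-1/\alpha$, by Silverstein and Choi (1995). ∎

*Proof of Proposition 2.2.* For $P=N(0,1)$, we have $u_r(J)=\frac12\mathrm E\log J$ for every $r$, and the claim follows.

Let $P$ be non-Gaussian. Then $\mathsf e'+\mathsf e^2<0$ on $(0,\infty)$. Indeed, equality in (G4) would make the posterior variance constant. The log-density of the channel output would then be quadratic, and $P$ would be Gaussian. In particular, $1/\mathsf e(r)-1-r$ is strictly increasing.

Put $A(r)=\mathrm E(1+\mathsf e(r)(J-1-r))^{-1}$. This function is continuous, because $1/J$ is integrable. Differentiation gives

$$\partial_ru_r(J)=\frac{\mathsf e'+\mathsf e^2}{2\mathsf e}\,\big(1-A(r)\big).$$

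The derivative is positive for $r>\|J\|_\infty$. So the minimizers form a nonempty compact set, and the positive ones satisfy (2.5).

Jensen's inequality in the variable $1/J$ gives $A(0)\le1$. If $A(0)<1$, then $u_r$ decreases near zero. Hence a minimizer at zero also satisfies (2.5).

For $0\le\Delta\le1$, the minimizers for $J+\Delta$ stay in a fixed compact interval, and $\partial_\Delta u_r(J+\Delta)$ is jointly continuous. The right derivative of the minimum at zero is therefore the least value of $\frac12\mathsf e(r)A(r)$ over the minimizers. Since $\mathsf e$ is decreasing, this value is $\frac12\mathsf e(r_*)$. ∎
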